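\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{mechanism}{Mechanism}
\newcommand{\E}{\mathbb E}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Beating the Random Dictator in Strategic Facility Location\\ on Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider randomized strategyproof mechanisms that place one facility on a network to minimize the total distance to $n$ agents. Since 2009, the best guarantee for general networks has been the ratio $2-\frac2n$ of the Random Dictator. We give a mechanism that is strategyproof and has a strictly better ratio on every network, for every $n\ge3$. It mixes the Random Dictator with a median computed under random log-uniform weights. Its ratio is $2-\Omega(\frac{\log n}{n})$, and we prove that this is optimal up to the constant in the second term. Applied to a random sample of the agents, the mechanism has ratio $2-\Omega(\frac{\log h}{h})$ on every network with no $K_h$ minor, independently of $n$. Together these results give a dichotomy: a class of graphs admits ratios bounded away from $2$, uniformly over edge lengths and populations, if and only if it excludes a minor. The method also gives a strategyproof $1.98$-approximation for Kemeny rank aggregation.
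\end{abstract}

\section{Introduction}

Locating a facility is the standard test case for approximate mechanism design without money~\cite{PT}. Agents report points of a metric space, and a mechanism chooses a point that should be close to them in total. No agent should be able to bring the facility closer to itself by lying.

Alon, Feldman, Procaccia and Tennenholtz~\cite{AFPT} began the study of approximation ratios for this problem on networks. On a tree, the median is strategyproof and optimal. Once there is a cycle, a theorem of Schummer and Vohra~\cite{SV} forces deterministic mechanisms to have ratio at least $n-1$. The \emph{Random Dictator} (RD), which returns a uniformly random report, has ratio $2-\frac2n$ everywhere. Alon et al.\ asked whether a strategyproof mechanism can have a ratio bounded away from $2$, and conjectured that this is impossible even on a circle.

Later work concentrated on the circle. Meir~\cite{Meir} improved on RD for three agents. Rogowski and Dziubi\'nski~\cite{RD25} obtained $\frac74$ for odd $n$. Chan, Lin and Wang~\cite{CLW}, whose paper is our starting point, obtained $\frac32$ for all $n$ and a lower bound of $1.088$. Computer search has since given bounds for three agents on particular small networks~\cite{RD26}. On general networks, and even on planar ones, we know of no published guarantee better than $2-\frac2n$ and no published lower bound above $1.1$. There is an obstacle to extending the circle mechanisms. They always select a reported location, and on a star no such mechanism beats $2-\frac2n$~\cite{Meir}.

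\subsection{Our Results}

We answer the question of Alon et al.\ for every class of graphs. For a class $\mathcal G$ of connected graphs, let $\rho_n(\mathcal G)$ be the supremum, over graphs in $\mathcal G$ and positive edge lengths, of the optimal ratio of a randomized strategyproof mechanism for $n$ agents.

\begin{theorem}[Dichotomy]\label{thm:main}
Let $\mathcal G$ be a class of connected graphs.
\begin{enumerate}
\item[(i)] If, for some $h\ge4$, no graph in $\mathcal G$ has a $K_h$ minor, then $\rho_n(\mathcal G)\le2-\Omega(\frac{\log h}{h})$ for all $n$. For planar graphs, $\rho_n(\mathcal G)\le1.998$.
\item[(ii)] Otherwise, $\rho_n(\mathcal G)=2-\Theta(\frac{\log n}{n})$.
\end{enumerate}
All implicit constants are absolute.
\end{theorem}

In particular, every individual network admits a ratio bounded away from $2$. Theorem~\ref{thm:main} follows from Theorems~\ref{thm:all}, \ref{thm:sample} and~\ref{thm:lower} below. Table~\ref{tab} lists the bounds.

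\begin{table}[ht]\centering
\begin{tabular}{lcc}\toprule
Spaces & Random Dictator & This paper\\\midrule
All networks & $2-2/n$ & $2-\Theta(\log n/n)$, tight\\
$K_h$-minor-free networks & $2-2/n$ & $2-\Omega(\log h/h)$\\
Planar networks & $2-2/n$ & $1.998$\\
Negative type, including rankings & $2-2/n$ & $1.98$\\\bottomrule
\end{tabular}
\caption{Approximation ratios for the social cost with $n$ agents.}\label{tab}
\end{table}

The upper bounds rest on a fact that holds in every metric space. Give each agent a random weight whose logarithm is uniform on an interval of length $T$, and minimize the weighted total distance. Then a misreport at distance $\delta$ from the truth gains at most $2\delta/T$ in expectation, however discontinuously the minimizer moves. Under RD the same misreport loses $\delta/n$, so a suitable mixture is exactly strategyproof. The weighted median receives only a small probability when $n$ is large. To avoid this loss we run the mechanism on a sample of constant size. An excluded minor ensures that a good location for the sample is also good for the population.

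For the lower bound, we divide the agents into many independent groups of three. Each group has little influence on anything except its own part of the outcome, and so it faces something close to a voting problem. We show that this problem must be resolved almost as a random dictatorship. The argument loses a small amount at each of $O(\log n)$ distance scales, which matches the logarithmic range of our weights.

\subsection{Other Related Work}

\paragraph{Mixtures and sampling.}
Mixing RD with a second rule is the approach of~\cite{RD25,CLW}, where both components are strategyproof. Using a strictly truthful component to repair a manipulable one appears in Nissim, Smorodinsky and Tennenholtz~\cite{NST}, and in Feldman and Wilf~\cite{FW}, who mix RD with the average on a line. Meir, Sandomirskiy and Tennenholtz~\cite{MST} analyze random committees that decide independent binary issues. Our Lemma~\ref{lem:minor} is a version of known VC-dimension bounds for minor-free graphs~\cite{CEV,BT,LW,KZ}.

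\paragraph{Impossibility results.}
If the facility is confined to a candidate set that need not contain the agents' locations, RD has ratio $3-\frac2n$, and this is optimal~\cite{MAMR,FFG}. Our lower bound is inspired by the random dictatorship theorems of Gibbard~\cite{Gib} and Hylland (see~\cite{DPS}), although it does not invoke them. Lederer~\cite{Led} proves impossibility results for deterministic strategyproof rank aggregation and asks what randomized rules other than RD can offer.

\section{Preliminaries}

Let $(X,d)$ be a compact metric space. The main example is a \emph{network}: a finite connected graph with positive edge lengths and the shortest-path metric. As in~\cite{AFPT,SV}, agents and the facility may lie in the interiors of edges.

A mechanism maps each profile $\mathbf x=(x_1,\dots,x_n)\in X^n$ to a random location $Y\in X$. An agent at $x$ has cost $\E\,d(x,Y)$. The mechanism is \emph{strategyproof} if no agent can lower its cost by changing its report, whatever the others report. It has \emph{ratio} at most $\rho$ if, for all profiles,
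\[
\E\sum_i d(x_i,Y)\le\rho\,\OPT(\mathbf x),\qquad\text{where }\OPT(\mathbf x)=\min_y\sum_i d(x_i,y).
\]
We often use the following standard observation~\cite{LSWZ}. Under a strategyproof mechanism, agents with the \emph{same} true location cannot gain by a joint deviation. To see this, change their reports one at a time.

\paragraph{Randomized mechanisms.}
For an integer $k\ge3$, put
\[
T=\ln\frac k2,\qquad \lambda=\frac{T}{2k+T}.
\]

\begin{mechanism}[Randomly Weighted Median (RWM)]
Given $k$ reports, draw independent weights $w_i\in[1,k/2]$ with $\ln w_i$ uniform on $[0,T]$. Return a minimizer of $\sum_iw_id(x_i,y)$ over $y\in X$, breaking ties by any fixed measurable rule.
\end{mechanism}

\begin{mechanism}[Mixed RD and RWM (MRW)]
Given $k$ reports, run $\mathrm{RWM}$ with probability $\lambda$ and $\mathrm{RD}$ with probability $1-\lambda$.
\end{mechanism}

\begin{mechanism}[Sampled MRW ($\mathrm{SMRW}_k$)]
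Given any number of reports, sample $k$ agents uniformly with replacement, and run $\mathrm{MRW}$ on their reports.
\end{mechanism}

On a network, the weighted cost is concave between consecutive vertices and reports. It therefore suffices to compare these finitely many points.

\section{Upper Bound}

We prove two theorems. The first needs no assumption on the space.

\begin{theorem}\label{thm:all}
For every compact metric space and every $n\ge3$, $\mathrm{MRW}$ is strategyproof and has ratio at most
\[
2-\frac{4+\ln(n/2)}{2n+\ln(n/2)}\;<\;2-\frac2n .
\]
\end{theorem}

A metric has \emph{negative type} if $d(x,y)=\|\psi(x)-\psi(y)\|^2$ for some map $\psi$ into a Hilbert space. Every subset of a Hamming cube is an example. So is the set of rankings under the Kendall tau distance, where minimizing social cost is Kemeny rank aggregation.

\begin{theorem}\label{thm:sample}
$\mathrm{SMRW}_k$ is strategyproof. For every number of agents, its ratio is at most
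\begin{enumerate}
\item[(i)] $2-\Omega(\frac{\log h}h)$ on $K_h$-minor-free networks, for a suitable $k=O(h)$;
\item[(ii)] $1.998$ on planar networks, for $k=400$;
\item[(iii)] $1.98$ on compact spaces of negative type, for $k=32$.
\end{enumerate}
\end{theorem}

\subsection{Setup}

The first lemma limits the gain from manipulating RWM.

\begin{lemma}[Bounded gain]\label{lem:gain}
Under $\mathrm{RWM}$, an agent at $x$ who reports $\tilde x$ lowers its cost by at most $2d(x,\tilde x)/T$.
\end{lemma}

\begin{proof}
Fix the reports and weights of the other agents, and let $R(y)$ be their weighted distance to $y$. For a weight $w$ of our agent, let
\[
g(w)=\min_y\{w\,d(x,y)+R(y)\},\qquad \tilde g(w)=\min_y\{w\,d(\tilde x,y)+R(y)\},
\]
and let $y_w$ and $\tilde y_w$ be the chosen minimizers. Both functions are Lipschitz. The affine function belonging to a minimizer touches the minimum from above. Hence $g'(w)=d(x,y_w)$ and $\tilde g'(w)=d(\tilde x,\tilde y_w)$ for almost all $w$.

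Put $u(w)=(g(w)-\tilde g(w))/w$. By the triangle inequality, $|u(w)|\le d(x,\tilde x)$. Using $\tilde y_w$ as a candidate in the definition of $g$ gives
\[
g(w)\le\tilde g(w)+w\bigl(d(x,\tilde y_w)-d(\tilde x,\tilde y_w)\bigr).
\]
Thus, almost everywhere, $d(x,\tilde y_w)\ge\tilde g'(w)+u(w)$, and the gain satisfies
\[
d(x,y_w)-d(x,\tilde y_w)\le g'(w)-\tilde g'(w)-u(w)=w\,u'(w).
\]
The weight has density $1/(Tw)$ on $[1,k/2]$. The expected gain is therefore at most $(u(k/2)-u(1))/T\le2d(x,\tilde x)/T$.
\end{proof}

Next we bound the cost of RWM. Fix reports $x_1,\dots,x_k$ and any point $o\in X$, and let $Y$ be the output of RWM. Define
\[
r_i=d(x_i,o),\qquad e_i=d(x_i,Y)-r_i,\qquad s_{ij}=r_i+r_j-d(x_i,x_j)\ge0 .
\]
Write $\bar r,\bar e$ for the averages over $i$, and $\bar s$ for the average over pairs $i\ne j$. The slack $\bar s$ measures how far RD is from its worst case. The next lemma shows that it also controls the error caused by the weights.

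\begin{lemma}[Excess and slack]\label{lem:slack}
There is a random variable $A\ge0$ with $\E A\le(\frac{k}{2T}-\frac12)\bar s$ such that
\[
\bar e\le A,\qquad d(o,Y)\le2\bar r+A,\qquad \frac1k\sum_i\max\{e_i,0\}\le2A+\frac32\bar s .
\]
\end{lemma}

\begin{proof}
Let $b_i=2w_i-1\in[1,k-1]$, so that $b_i\le\sum_{j\ne i}b_j$. Form a circle from arcs of lengths $b_1,\dots,b_k$ in uniformly random order. Let $a_{ij}$ be the length of the part of arc $i$ that is antipodal to arc $j$. Then $a_{ij}=a_{ji}\ge0$, $a_{ii}=0$ and $\sum_ja_{ij}=b_i$. By symmetry, $\E a_{ij}=\E b_1/(k-1)$ for $i\neq j$. Set $A=\frac1k\sum_{i<j}a_{ij}s_{ij}$. Then $\E A=(\E w_1-\frac12)\bar s$, and $\E w_1=(k/2-1)/T$.

The choice of $Y$ gives $\sum_iw_ie_i\le0$. The triangle inequality gives $t_{ij}:=e_i+e_j+s_{ij}\ge0$. Hence
\[
\sum_ie_i=2\sum_iw_ie_i-\sum_{i<j}a_{ij}(e_i+e_j)\le kA .
\]
The second claim follows by averaging $d(o,Y)\le2r_i+e_i$. Finally, for distinct $i,j,l$,
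\[
2e_i=t_{ij}+t_{il}-t_{jl}-s_{ij}-s_{il}+s_{jl}\le t_{ij}+t_{il}+s_{jl}.
\]
The right side is nonnegative, so it also bounds $2\max\{e_i,0\}$. Its average over all triples is $4\bar e+3\bar s$, which proves the third claim.
\end{proof}

\subsection{Arbitrary Metric Spaces}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Here $k=n$. A misreport at distance $\delta$ loses $\delta/k$ under RD and gains at most $2\delta/T$ under RWM. Since
\begin{equation}\label{eq:balance}
\frac{2\lambda}{T}=\frac{1-\lambda}{k},
\end{equation}
the mixture is strategyproof.

Let $o$ be optimal. The average cost of an agent under RD is $(1-\frac1k)(2\bar r-\bar s)$. Under RWM it is at most $\bar r+\frac k{2T}\bar s$, by Lemma~\ref{lem:slack}. Under MRW it is therefore at most
\[
\frac{T\bar r+\frac k2\bar s+(2k-2)(2\bar r-\bar s)}{2k+T}\le\Bigl(2-\frac{4+T}{2k+T}\Bigr)\bar r .\qedhere
\]
\end{proof}

\subsection{Excluded Minors and Negative Type}

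Fix $o\in X$ and write $e_y(x)=d(x,y)-d(x,o)$. Let $\mathcal B$ be the family of all sets $\{x:e_y(x)>c\}$ with $y\in X$ and $c\in\mathbb R$. The next proof follows the method of~\cite{CEV,BT,LW,KZ}.

\begin{lemma}[Dimension]\label{lem:minor}
In a $K_h$-minor-free network with $h\ge4$, the family $\mathcal B$ has VC dimension at most $h-1$.
\end{lemma}

\begin{proof}
Suppose that $x_1,\dots,x_h$ are shattered, and put $f_i(y)=e_y(x_i)$. For every set $I$ of one or two indices there is a point $y_I$ with $f_i(y_I)<f_l(y_I)$ for all $i\in I$ and $l\notin I$. Subdivide edges so that all $x_i$ and $y_I$ are vertices. This creates no $K_h$ minor.

Let $C_i$ be the set of vertices $y$ for which $i$ is the least index minimizing $f_i(y)$. Along a shortest path to $x_i$, the function $f_i$ decreases at unit speed, and no $f_l$ decreases faster. Such a path therefore stays in $C_i$ if it starts there. Since $y_{\{i\}}\in C_i$, the set $C_i$ is connected and contains $x_i$.

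The vertex $y_{\{i,j\}}$ lies in $C_i\cup C_j$, say in $C_i$. Along a shortest path from it to $x_j$, we have $f_j<f_l$ for all $l\notin\{i,j\}$. This path stays in $C_i\cup C_j$, so some edge joins $C_i$ to $C_j$. The sets $C_i$ thus form a $K_h$ minor, a contradiction.
\end{proof}

We use two standard sampling bounds. Let $\mu$ be a finitely supported distribution, let $\hat\mu$ be the empirical distribution of $k$ independent samples, and put $D=\sup_{B\in\mathcal B}(\mu(B)-\hat\mu(B))\in[0,1]$. If $\mathcal B$ has VC dimension at most $v\ge1$, then
\begin{equation}\label{eq:vc}
\E D=O\bigl(\sqrt{v/k}\bigr),\qquad \E D\le\sqrt{\tfrac2k\ln\textstyle\sum_{i\le v}\binom ki}.
\end{equation}
The first is~\cite[Theorem~8.3.23]{Ver}. The second follows from symmetrization, Massart's lemma applied to the functions $\one_B-\frac12$, and the Sauer--Shelah lemma~\cite[Chapters~6 and~26]{SSBD}.

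\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Conditional on the sampled indices, an agent controls some number of reports that share one true location. Strategyproofness thus follows from Theorem~\ref{thm:all}.

Let $\mu$ be the distribution of the location of a uniformly random agent, let $o$ be optimal for the whole population, and let $r=\OPT/n$. Apply the notation of Lemma~\ref{lem:slack} to the sample, and put $\Delta=\E\bar s$. The RD component has average cost $2r-\Delta$ over the population. The RWM component has average cost $r+\E\int e_Y\,d\mu$. By \eqref{eq:balance}, the ratio is at most $2-\gamma\lambda$ whenever
\begin{equation}\label{eq:goal}
\E\int e_Y\,d\mu\le(1-\gamma)r+\frac{2k}{T}\Delta .
\end{equation}

Since $e_Y\le d(o,Y)$ everywhere, Lemma~\ref{lem:slack} gives
\[
\int e_Y\,d\mu\le\int_0^{d(o,Y)}\mu(e_Y>c)\,dc
\le\frac1k\sum_i\max\{e_i,0\}+D\,d(o,Y)
\le3A+\frac32\bar s+2D\bar r .
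\]
The first two terms have total expectation at most $\frac{3k}{2T}\Delta$. Resampling the $i$th point changes $D$ by at most $1/k$ and makes it independent of $r_i$. Hence $\E[D\bar r]\le(\E D+1/k)r$, and \eqref{eq:goal} holds with $\gamma=1-2\E D-2/k$.

For (i), Lemma~\ref{lem:minor} and \eqref{eq:vc} give $\gamma\ge\frac12$ when $k$ is a large constant times $h$. Then $\lambda=\Omega(\log h/h)$. For (ii), take $v=4$ and $k=400$. The binomial sum is below $1.1\cdot10^9$, so $\E D<0.323$ and $\gamma>0.34$. Since $\lambda>0.0065$, we get $\gamma\lambda>0.002$.

For (iii), translate so that $\psi(o)=0$. Then $e_y(x)=\|\psi(y)\|^2-2\langle\psi(x),\psi(y)\rangle$. Let $z$ be the sample mean of $\psi$ minus its population mean, so that $\E\|z\|^2\le r/k$. We have
\[
\int e_Y\,d\mu=\bar e+2\langle z,\psi(Y)\rangle\le A+\frac{d(o,Y)}8+8\|z\|^2\le\frac98A+\frac{\bar r}4+8\|z\|^2 .
\]
For $k=32$ this gives \eqref{eq:goal} with $\gamma=\frac12$, and $\lambda>0.04$.
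\end{proof}

\section{Lower Bound}

We now show that Theorem~\ref{thm:all} has the right order on every class to which Theorem~\ref{thm:sample}(i) does not apply. Notation is local to this section.

\begin{theorem}\label{thm:lower}
If every complete graph is a minor of some graph in $\mathcal G$, then $\rho_n(\mathcal G)\ge2-O(\frac{\log n}n)$.
\end{theorem}

\subsection{Reduction to a Finite Space}

A \emph{mechanism with surcharge} returns, for each profile, a random location and a number $\tau\in[0,8]$ that is added to every agent's cost. Strategyproofness and the ratio are defined using these costs, with $\OPT$ unchanged. The surcharge accounts for facilities placed in the interiors of edges.

\begin{lemma}[Reduction]\label{lem:reduce}
Let $\mathcal G$ be as in Theorem~\ref{thm:lower}. Every finite metric space $X$ of diameter at most $3$ has an $n$-agent strategyproof mechanism with surcharge whose ratio is at most $\rho_n(\mathcal G)$.
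\end{lemma}

\begin{proof}
For large $m$, make $X^m$ a graph by joining tuples that differ in one coordinate. If the differing entries are $p$ and $q$, give the edge length $d(p,q)/m$. The distance from $(x,\dots,x)$ to $(p_1,\dots,p_m)$ is then $\frac1m\sum_id(x,p_i)$.

Choose $G\in\mathcal G$ with this graph as a minor. As $G$ is connected, we may assume that the branch sets partition its vertices. Give the edges inside branch sets total length at most $1/m$. For each edge of $X^m$, give its length to one corresponding edge of $G$. Give all other edges length $m$. Distances between vertices of $G$ agree with those between their tuples up to $1/m$, and so are at most $4$. Represent $x\in X$ by a vertex $\hat x$ in the branch set of $(x,\dots,x)$.

Run on these representatives a strategyproof mechanism of ratio at most $\min\{2,\rho_n(\mathcal G)+1/m\}$. Let $p$ be a vertex nearest to its output $Y$, and let $t=d(p,Y)$. Return a uniformly random coordinate of the tuple of $p$, with surcharge $\E t$. Every agent is at distance at least $t$ from $Y$, so $\E t\le8$.

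For every $x\in X$, the difference $d(\hat x,p)+t-d(\hat x,Y)$ lies in $[0,\min\{4,2t\}]$. It is $O(1/m)$ unless $Y$ is on an edge of length $m$. On such an edge it vanishes unless $t>m/2-2$, an event of probability $O(1/m)$. All expected costs are thus preserved up to $O(1/m)$. Since $X^n$ is finite, the resulting mechanisms converge along a subsequence as $m\to\infty$. The limit has the required properties.
\end{proof}

\subsection{The Construction}

Assume that $n$ is large, and let $k=\lfloor n/3\rfloor$. Let $\varepsilon$ be the power of two in $(\frac1{2k},\frac1k]$, and let $K=k/\varepsilon$. Let $\mathcal O$ be the set of triples $y=(y^1,y^2,y^3)$ of words of length $2K$ over a three-letter alphabet. A \emph{type} is a function $s:\mathcal O\to[0,1]$. We keep only the finitely many types that occur below. All norms are supremum norms.

\paragraph{The space.}
The space $X$ has a \emph{center} for every $\mathbf y=(y_1,\dots,y_k)\in\mathcal O^k$, a \emph{site} $(g,s)$ for every $g\in\{1,\dots,k\}$ and type $s$, and one more site $x_0$. Set
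\[
d((g,s),\mathbf y)=3-2s(y_g),\qquad d((g,s),(g,s'))=2\|s-s'\|,\qquad d(x_0,\mathbf y)=1 .
\]
All other pairs of distinct points are at distance $2$. This is a metric: site--center distances lie in $[1,3]$, all other distances are at most $2$, and $|s(y)-s'(y)|\le\|s-s'\|$.

We form $k$ groups of three agents, and place the at most two remaining agents at $x_0$. Each group $g$ independently receives a triple of types $(s_1,s_2,s_3)$ from a distribution $\pi$, and occupies the sites $(g,s_i)$. It remains to define $\pi$.

\paragraph{Frames and patterns.}
A random \emph{frame} $F$ consists of the following independent choices:
\begin{itemize}
\item for each $i\in\{1,2,3\}$, a word $v_i$ with uniform letters and length uniform in $\{0,\dots,K-1\}$;
\item for each $i$, a uniform bijection naming the three letters $a,b,c$;
\item a uniform ordering of the three agents of the group.
\end{itemize}
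Let $\delta_i(y)$ be $|v_i|$ minus the length of the longest common prefix of $v_i$ and $y^i$. Let $e_i(y)$ be the name, under the $i$th bijection, of the letter of $y^i$ in position $|v_i|+1$. Put
\[
W(y)=\prod_{i=1}^3\max\{1-\varepsilon\delta_i(y),0\},\qquad e(y)=e_1(y)e_2(y)e_3(y)\in E:=\{a,b,c\}^3 .
\]
A \emph{pattern} is a function $f:E\cup\{*\}\to[0,1]$. In the frame $F$ it defines the type
\[
f^F(y)=W(y)f(e(y))+(1-W(y))f(*).
\]
A triple $P$ of patterns defines a triple $P^F$ of types, assigned to the agents in the order given by $F$. We write $f^3$ for the unanimous triple $(f,f,f)$.

\paragraph{The patterns we use.}
Indicators of subsets of $E$ are patterns that vanish at $*$. Let $Z'=\one_{\{e_3=a\}}$ and $Z=\one_{\{e_2=e_3=a\}}$. We identify a \emph{loss vector} $\alpha=(\alpha_a,\alpha_b,\alpha_c)\in[0,1]^3$ with the pattern $Z\cdot(1-\alpha_{e_1})$.

Fix the absolute constants $\kappa=2^{-9}$ and $J=\kappa^{-2}$. For $0\le j\le J$ let $\sigma_j=2^{-j}\kappa\varepsilon$, so that $\sigma_j=\Theta(\varepsilon)$. Define the loss vectors
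\[
S=(\varepsilon,0,\sigma_0),\qquad R=(\sigma_0,\varepsilon,0),\qquad C_D=(0,D,\varepsilon),\qquad S_j=(\kappa\sigma_j,0,\varepsilon),
\]
where $D$ ranges over the powers of two in $[\sigma_J,1]$. Let $H$ be the pattern equal to $1$ at $aaa$, to $0$ at $baa$, and to $1-\kappa$ elsewhere, including at $*$.

The \emph{probes} are the unanimous triples of $\one_E,Z',Z,\one_{\{aaa\}},H,S$ and $C_D$, the triples
\begin{gather*}
P^*=(S,C_{\sigma_0},R),\qquad P_j=(S,C_{\sigma_j},C_{\sigma_j}),\\
P_{j,D}=(S_j,C_D,C_D)\ \ (D\ge\sigma_j),\qquad P_j^H=(S_j,H,H),
\end{gather*}
and the images of all of these under cyclic permutations of the three coordinates of $E$. There are $O(\log k)$ probes.

For $1\le j\le J$, the \emph{target} $\Gamma_j$ consists of $S_j$ and its two images under these permutations. In a target, the three agents most prefer $baa$, $aba$ and $aab$, respectively. Each gives value $0$ to the favorites of the other two, and value almost $1$ to $aaa$.

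Choose $P$ to be a uniform target with probability $0.9$, a uniform probe with probability $0.05$, and a uniform one of the three images of $Z^3$ with probability $0.05$. Let $\pi$ be the distribution of $P^F$ for an independent frame $F$. We call targets and probes \emph{listed} triples.

Every pattern above is at least $1-\varepsilon$ at $aaa$, and every frame has some $y$ with $W(y)=1$ and $e(y)=aaa$. Every profile that we generate therefore satisfies
\begin{equation}\label{eq:opt}
\OPT\le(1+2\varepsilon)n .
\end{equation}

\subsection{The Mechanism Seen by One Group}

Fix a strategyproof mechanism with surcharge on $X$. For a profile, let $q$ be the probability that it selects a center, and let $\Lambda=q+\tau\in[0,9]$. Let $\bar q\le\bar\Lambda$ be their means over our random profile. Errors will be measured by
\[
\xi=\frac{\log k}k+\sqrt{\frac{\bar\Lambda\log k}{k}} .
\]
Note that $\varepsilon=O(\xi)$ and $\xi=O(1)$.

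Given any triple $Q$ of types, choose $g$ uniformly, assign $Q$ to group $g$, and draw the other groups from $\pi$. In this experiment, let $\nu_Q(y)$ be the probability of selecting a center with $y_g=y$, let $p_Q(s')$ be the probability of selecting $(g,s')$, and let $\Lambda_Q$ be the mean of $\Lambda$. By the definition of $d$, the expected cost at the site $(g,s)$ is $2+\bar\Lambda-2V_Q(s)$, where
\begin{equation}\label{eq:value}
V_Q(s)=\langle s,\nu_Q\rangle+\sum_{s'}p_Q(s')\bigl(1-\|s-s'\|\bigr)+\frac{\bar\Lambda-\Lambda_Q}2 .
\end{equation}

We now average over frames. For a triple $P$ of patterns, put
\[
V_P(f)=\E_FV_{P^F}(f^F),\qquad U(f)=V_{f^3}(f),\qquad L_P=\E_F\sum_{s'}p_{P^F}(s').
\]
Let $m_P$ be the nonnegative measure on $E\cup\{*\}$ defined by $\langle f,m_P\rangle=\E_F\langle f^F,\nu_{P^F}\rangle$. None of these quantities depends on the order of the entries of $P$.

\begin{lemma}[Small influence]\label{lem:influence}
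Write $V_P(f)=\langle f,m_P\rangle+\varphi_P(f)$.
\begin{enumerate}
\item[(i)] If $P'$ arises from $P$ by replacing some copies of $f$ with arbitrary patterns, then $V_P(f)\ge V_{P'}(f)$. In particular, $U(f)\ge V_{P'}(f)$ for all $P'$.
\item[(ii)] $|\varphi_P(f)-\varphi_P(f')|\le L_P\|f-f'\|$.
\item[(iii)] $\sum_{P\text{ listed}}L_P=O(\frac{\log k}k)$, and $L_P=O(\frac1k)$ for each of the three images of $Z^3$.
\item[(iv)] For listed $P$, we have $|\varphi_P(f)|=O(\xi)$ for all $f$, and $m_P$ has total mass $\bar q\pm O(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Agents of one group with the same pattern have the same location, which gives (i). Part (ii) follows from \eqref{eq:value} and $\|f^F-f'^F\|\le\|f-f'\|$.

Different groups have disjoint sets of sites, so $\E_{Q\sim\pi}\sum_{s'}p_Q(s')\le1/k$. Each listed triple is chosen with probability $\Omega(1/\log k)$, and each image of $Z^3$ with probability $\Omega(1)$. This gives (iii).

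The triples $Q_1,\dots,Q_k$ of the groups are independent. The variables $\E[\Lambda\mid Q_g]-\bar\Lambda$ are thus projections of $\Lambda$ onto mutually orthogonal subspaces, and their variances sum to at most $\E\Lambda^2\le9\bar\Lambda$. By Jensen's inequality, $\E_{Q\sim\pi}(\Lambda_Q-\bar\Lambda)^2\le9\bar\Lambda/k$. For listed $P$ it follows that $\E_F(\Lambda_{P^F}-\bar\Lambda)^2=O(\xi^2)$. The same argument applies to $q$. Together with (iii), this gives (iv).
\end{proof}

A mechanism might try to ignore small differences in preference. The words prevent this. Agents who agree on a letter can claim a longer word $v_i$, and the distribution of frames hardly changes when they do.

\begin{lemma}[Approximate unanimity]\label{lem:unanimity}
Let $f$ be a pattern that vanishes at $*$ and does not depend on $e_i$. Let $\alpha\in[0,1]^3$ have a zero entry, and put $f'=f\cdot(1-\alpha_{e_i})$. Then
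\[
U(f')\ge U(f)-O\bigl(L_{f^3}+1/k\bigr)\,(\|\alpha\|+\varepsilon).
\]
\end{lemma}

\begin{proof}
Let $r=\max\{1,\lceil\|\alpha\|/\varepsilon\rceil\}\le1/\varepsilon$. Fix a name at which $\alpha$ vanishes. Obtain $F'$ from $F$ by appending to $v_i$ the letter with this name and then $r-1$ uniform letters, and by drawing the $i$th naming afresh. The distributions of $F$ and $F'$ have total variation distance $r/K=\varepsilon r/k$.

We claim that
\[
f^{F'}\le f'^F\le f^{F'}+\varepsilon r .
\]
Only the factor for coordinate $i$ differs between the two types. Suppose first that $y^i$ begins with $v_i$ followed by the first appended letter. Then this factor is $1$ in $f'^F$ and lies in $[1-\varepsilon r,1]$ in $f^{F'}$. In all other cases $\delta_i(y)$ increases by exactly $r$. The two factors are then $\omega(1-\alpha_{e_i})$ and $\max\{\omega-\varepsilon r,0\}$ for some $\omega\in[0,1]$, and the claim follows from $\|\alpha\|\le\varepsilon r$.

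Three agents of type $f'^F$ may report the unanimous triple $Q$ of type $f^{F'}$. By the claim and \eqref{eq:value}, this gives them value at least $V_Q(f^{F'})-\varepsilon r\sum_{s'}p_Q(s')$. All these quantities are bounded by absolute constants. Averaging therefore gives $U(f')\ge U(f)-\varepsilon rL_{f^3}-O(\varepsilon r/k)$, and $\varepsilon r\le\|\alpha\|+\varepsilon$.
\end{proof}

Put $u=U(\one_E)$. By Lemma~\ref{lem:influence}(i) and (iv),
\begin{equation}\label{eq:mass}
m_P(E)\le u+O(\xi)\ \text{ for listed }P,\qquad -O(\xi)\le u\le\bar\Lambda+O(\xi).
\end{equation}
Apply Lemma~\ref{lem:unanimity} with $\alpha=(0,1,1)$ along the sequence $\one_E,Z',Z,\one_{\{aaa\}}$. Using \eqref{eq:mass} for the upper bounds, we obtain
\begin{equation}\label{eq:U}
U(Z)=u\pm O(\xi),\qquad U(\one_{\{aaa\}})=u\pm O(\xi).
\end{equation}

\subsection{Forcing a Random Dictatorship}

The next lemma shows that, on the targets, each agent's favorite receives nearly a third of the available mass $u$. Little remains for the compromise $aaa$.

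\begin{lemma}[Favorites]\label{lem:favorite}
For each $e\in\{baa,aba,aab\}$,
\[
\frac1J\sum_{j=1}^Jm_{\Gamma_j}(e)\ge\Bigl(\frac13-10\kappa\Bigr)u-O(\xi).
\]
\end{lemma}

\begin{proof}
We treat $e=baa$. The other cases use the permuted probes in the same way. Write $a_P,b_P,c_P$ for the masses of $aaa,baa,caa$ under $m_P$, and put
\[
M_P=U(Z)-V_P(Z)\ge0,\qquad N_P=M_P+\varepsilon c_P .
\]
By Lemma~\ref{lem:influence}(ii), the \emph{loss} at $P$ of an agent with loss vector $\alpha$ is
\begin{equation}\label{eq:loss}
U(Z)-V_P(\alpha)=M_P+\alpha_aa_P+\alpha_bb_P+\alpha_cc_P\pm L_P\|\alpha\| .
\end{equation}
By Lemma~\ref{lem:influence}(i), agents with the same vector cannot reduce this loss by deviating. For listed $P$, \eqref{eq:U} gives
\begin{equation}\label{eq:sum}
a_P+b_P+c_P=u-M_P\pm O(\xi).
\end{equation}
If $P=\alpha^3$ and $\alpha$ has a zero entry, Lemma~\ref{lem:unanimity} with $f=Z$ gives
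\begin{equation}\label{eq:unan}
M_P+\alpha_aa_P+\alpha_bb_P+\alpha_cc_P=O(L_P+1/k)(\|\alpha\|+\varepsilon).
\end{equation}
In Steps 1--3 all loss vectors have norm $\varepsilon$, so the error in \eqref{eq:loss} is $O(\xi\varepsilon)$.

\medskip\noindent\emph{Step 1: a pair with weak preferences.}
Put $\eta_j=N_{P_j}/\sigma_j\ge0$ and $B_j=b_{P_j}+\eta_j$. The two agents with vector $C_{\sigma_j}$ have loss $\sigma_jB_j\pm O(\xi\varepsilon)$ at $P_j$. They may both report $S$, and $N_{S^3}=O(\xi\varepsilon)$ by \eqref{eq:unan}. Hence $B_j\le u+O(\xi)$. For $j<J$ they may also report $C_{\sigma_{j+1}}$, which gives
\[
B_j\le b_{P_{j+1}}+\tfrac12\eta_{j+1}+O(\xi)=B_{j+1}-\tfrac12\eta_{j+1}+O(\xi).
\]
Since $J$ is a constant, summing yields
\begin{equation}\label{eq:eta}
B_j\ge B_0-O(\xi),\qquad\sum_{j=1}^J\eta_j\le2u+O(\xi).
\end{equation}

\noindent\emph{Step 2: a Condorcet cycle.}
The three vectors in $P^*$ are cyclic shifts of one another. The naming and the agent order in a frame are uniform, so $a_{P^*}=b_{P^*}=c_{P^*}$. The agent with vector $R$ may report $C_{\sigma_0}$, producing $P_0$. Step 1 gives $M_{P_0}\le\sigma_0(u+O(\xi))$, and so
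\[
M_{P^*}+\varepsilon b_{P^*}\le M_{P_0}+\sigma_0a_{P_0}+\varepsilon b_{P_0}+O(\xi\varepsilon)\le\varepsilon\bigl(b_{P_0}+2\kappa u+O(\xi)\bigr).
\]
In particular $M_{P^*}=O(\varepsilon)$, so $b_{P^*}=u/3\pm O(\xi)$ by \eqref{eq:sum}. Therefore
\[
B_0\ge b_{P_0}\ge\bigl(\tfrac13-2\kappa\bigr)u-O(\xi).
\]

\noindent\emph{Step 3: weakening the single agent's preference.}
Let $P=P_{j,\sigma_j}$. The agent with vector $S_j$ may report $S$, so
\[
N_P+\kappa\sigma_ja_P\le N_{P_j}+\kappa\sigma_ja_{P_j}+O(\xi\varepsilon).
\]
Hence $M_P=O(\varepsilon)$. Since $\kappa\sigma_j\le\varepsilon$, we also get $a_P+c_P\le\eta_j/\kappa+u-b_{P_j}+O(\xi)$. By \eqref{eq:sum}, \eqref{eq:eta} and Step 2,
\[
b_{P_{j,\sigma_j}}\ge b_{P_j}-\frac{\eta_j}\kappa-O(\xi)\ge\bigl(\tfrac13-2\kappa\bigr)u-\frac{2\eta_j}\kappa-O(\xi).
\]

\noindent\emph{Step 4: strengthening the pair's preference.}
Let $D\ge\sigma_j$, so that $\|C_D\|+\varepsilon=O(D)$. At $P_{j,D}$ the single agent may report $C_D$. By \eqref{eq:loss} and \eqref{eq:unan},
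\[
N_{P_{j,D}}\le\sigma_j\bigl(\kappa u+O(\xi)\bigr)+O\bigl(L_{C_D^3}+1/k\bigr)D .
\]
For $D\le\frac12$ the pair may report $C_{2D}$, so
\[
Db_{P_{j,D}}\le Db_{P_{j,2D}}+N_{P_{j,2D}}+O\bigl(L_{P_{j,D}}+L_{P_{j,2D}}\bigr)D .
\]
Combining the two inequalities gives
\[
b_{P_{j,D}}-b_{P_{j,2D}}\le\frac{\sigma_j}D\bigl(\kappa u+O(\xi)\bigr)+O\bigl(L_{C_{2D}^3}+L_{P_{j,D}}+L_{P_{j,2D}}+1/k\bigr).
\]
Sum over the $O(\log k)$ values $D=\sigma_j,2\sigma_j,\dots,\frac12$. The factors $\sigma_j/D$ sum to at most $2$. The last terms sum to $O(\frac{\log k}k)$ by Lemma~\ref{lem:influence}(iii). Thus
\[
b_{P_{j,1}}\ge b_{P_{j,\sigma_j}}-2\kappa u-O(\xi).
\]

\noindent\emph{Step 5: passing to the target.}
For listed $P$, Lemma~\ref{lem:influence}(iv) gives
\begin{equation}\label{eq:H}
V_P(H)=(1-\kappa)\bar q+\kappa a_P-(1-\kappa)b_P\pm O(\xi).
\end{equation}
At the unanimous triple of $\one_{\{aaa\}}$, the mass of $aaa$ is $u\pm O(\xi)$ and that of $baa$ is $O(\xi)$, by \eqref{eq:mass} and \eqref{eq:U}. Three agents with pattern $H$ may report this triple, so $a_{H^3}\ge u-O(\xi)$.

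Now let $P=P_j^H$. Its single agent may report $H$, which gives $a_P+b_P+c_P\ge u-O(\xi)$. The pair in $P_{j,1}$ has vector $C_1=(0,1,\varepsilon)$ and may report $H$, which gives
\[
a_P+c_P\le a_{P_{j,1}}+c_{P_{j,1}}+O(\xi)\le u-b_{P_{j,1}}+O(\xi).
\]
Hence $b_P\ge b_{P_{j,1}}-O(\xi)$. Finally, the two agents with pattern $H$ in $P$ may report the other two patterns of $\Gamma_j$. By \eqref{eq:H},
\[
b_{\Gamma_j}\ge b_P-\frac{\kappa}{1-\kappa}a_P-O(\xi)\ge b_P-2\kappa u-O(\xi).
\]

Steps 3--5 together give $b_{\Gamma_j}\ge(\frac13-6\kappa)u-2\eta_j/\kappa-O(\xi)$. Averaging over $j$ with \eqref{eq:eta} and $J=\kappa^{-2}$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Apply the analysis above to the mechanism supplied by Lemma~\ref{lem:reduce}. The average of the three patterns of a target is $0$ at $*$, equals $\frac13$ at $baa$, $aba$ and $aab$, and is at most $1$ elsewhere. By \eqref{eq:mass} and Lemma~\ref{lem:favorite}, the mean value $V$ of an agent in a uniform target is at most
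\[
u-2\bigl(\tfrac13-10\kappa\bigr)u+O(\xi)\le0.4\bar\Lambda+O(\xi).
\]
In a probe it is at most $\bar\Lambda+O(\xi)$. Under $\pi$ it is therefore at most $0.46\bar\Lambda+O(\xi)$. The mean cost of the $3k$ agents in the groups is thus at least
\[
2+0.08\bar\Lambda-O\Bigl(\frac{\log k}k+\sqrt{\frac{\bar\Lambda\log k}k}\Bigr)\ge2-O\Bigl(\frac{\log k}k\Bigr),
\]
by the inequality of arithmetic and geometric means. Comparing with \eqref{eq:opt},
\[
\rho_n(\mathcal G)\ge\frac{3k\,\bigl(2-O(\log k/k)\bigr)}{(1+2\varepsilon)n}=2-O\Bigl(\frac{\log n}n\Bigr).\qedhere
\]
\end{proof}

\section{Conclusion}

For $n\ge3$, the Random Dictator is not optimal on any network with at least one edge. The improvement available on a class of graphs is a positive constant if the class excludes a minor, and is $\Theta(\log n/n)$ otherwise. Randomly weighted medians attain both bounds.

The exact constants remain open. We have not optimized the planar bound, and we do not know whether $\log h/h$ is the right dependence on the excluded minor. Our general guarantees also do not improve the bounds of~\cite{CLW} for the circle. Finally, the rank aggregation mechanism computes an exact weighted Kemeny ranking of $32$ votes, and it would be interesting to beat $2$ there in polynomial time.

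\end{document}
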